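# A universal limit law for the maximum of a branching random walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a supercritical non-lattice branching random walk with finite mean offspring number. Exclude the edge case, in which the speed equals the largest possible step. We prove that the maximum converges in law after centring if and only if the intensity measure has one positive exponential moment. The limit is always a randomly shifted Gumbel law. No variance, $L\log L$, tail-regularity or "boundary case" assumption is needed, and siblings may be arbitrarily dependent. In the same generality we obtain a lattice version, a Seneta–Heyde theorem, and the structure of all limit points of the extremal process. Tightness of the maximum holds under the exponential moment alone. We also find the limit law of the minimal position in a branching-stable point measure. The main tool is a nonlinear ratio limit theorem.

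## 1. Introduction

A particle at $0$ has children at positions $(V_i)_{1\le i\le N}$, where $N\in\{0,1,\dots,\infty\}$ and $\mathbb EN>1$. Each child reproduces independently in the same way, relative to its own position. Let $V(v)$ be the position of the individual $v$, and $|v|$ its generation. Put
$$M_n=\sup_{|v|=n}V(v),\qquad \mu=\mathbb E\sum_i\delta_{V_i},\qquad m(\theta)=\int e^{\theta y}\mu(dy),$$
with $\sup\emptyset=-\infty$. Let $S$ be the event that no generation is empty, and let $\rho=\mathbb P(S)>0$. Our basic hypothesis is

**(E)** $\;m(\theta)<\infty$ for some $\theta>0$.

Under (E), the Hammersley–Kingman–Biggins theorem (see [19, Theorem 1.3]) states that
$$M_n/n\to c:=\inf_{\theta>0}\theta^{-1}\log m(\theta)\in\mathbb R\qquad\text{a.s. on }S.\tag{1}$$

Let $r=\sup\operatorname{supp}\mu$. The **edge case** is the case $r<\infty$, $\mu(\{r\})\ge1$. Under (E) it is equivalent to $c=r$, because $m(\theta)e^{-\theta r}\downarrow\mu(\{r\})$ when $r<\infty$. Outside the edge case, the infimum in (1) is attained (by lower semicontinuity) at a unique (by strict convexity) point $\theta_*\in(0,\infty)$.

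Bertoin, Cortines and Mallein [7] introduced branching-stable point measures as candidate attractors for branching dynamics. Bertoin and Yang [8] gave conditions for convergence to them. After reflection, the branching-stable laws with negative exponent lie in the edge case, with $M_n\equiv0$. This paper determines the attractor for the maximum outside the edge case. The problem of describing $M_n$ beyond (1) goes back to Hammersley.

### Previous results

* **Tightness.** Dekking and Host [14] treated steps bounded on one side. Bramson and Zeitouni [12] assumed $\mathbb EN^{1+\varepsilon}<\infty$ and a uniform exponential bound on tail ratios. Addario-Berry and Reed [1] also located the maximum, under moment assumptions.
* **Log-concave steps.** Bachmann [5] proved convergence around the median for independent steps with a log-concave density.
* **The boundary case.** Aïdékon [2] proved convergence in law for non-lattice walks whose tilted step law $e^{\theta_*(y-c)}\mu(dy)$ has mean $c$ and finite variance, under further conditions of $L\log^2L$ type. See also [11]. Madaule [15] proved convergence of the extremal process in this setting.
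* **Outside the boundary case.** Barral, Hu and Madaule [6] proved convergence when the tilted step has a regularly varying tail density. Chen and Hou [13] treated stretched exponential densities of index $b<1/2$ and left $b\in[1/2,1)$ open. Both papers assume an $L\log L$ condition.
* **Seneta–Heyde norming.** The main results are due to Biggins and Kyprianou [9] away from the boundary case, Aïdékon and Shi [3] in the boundary case with finite variance, and Boutaud and Maillard [10] for tilted steps attracted to a stable law.

### New results

**Theorem 1 (tightness).** *Under (E) there are constants $b_n$ such that $(M_n-b_n)$ is tight under $\mathbb P(\cdot\mid S)$. Conversely, if $\mathbb EN<\infty$ and such constants exist, then (E) holds.*

Outside the edge case we use the condition

**(H)** $\;m(\theta)<\infty$ for some $\theta\in[0,\theta_*)$.

It holds automatically when $\mathbb EN<\infty$.

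The walk is *lattice* if $\operatorname{supp}\mu\subset a+\sigma\mathbb Z$ for some $a$ and $\sigma>0$. We then take $a\in\operatorname{supp}\mu$ and $\sigma$ maximal, and put $L_n=na+\sigma\mathbb Z$. Otherwise we put $L_n=\mathbb R$.

**Theorem 2 (the limit law).** *Assume (E) and (H), outside the edge case. Let $W_n=\sum_{|v|=n}e^{\theta_*(V(v)-cn)}$.*

1. *There are constants $a_n>0$ with $a_{n+1}/a_n\to1$ such that $a_nW_n$ converges in probability to a finite variable $W$, and $\{W>0\}=S$ a.s.*
2. *There are constants $b_n$ with $b_{n+1}-b_n\to c$ such that*
$$\sup_{x\in L_n}\Big|\mathbb P(M_n\le x)-\mathbb E\exp\big(-We^{-\theta_*(x-b_n)}\big)\Big|\to0 .$$
3. *In the non-lattice case, conditionally on $S$,*
$$(M_n-b_n,\;W)\Rightarrow\big(\theta_*^{-1}(\log W+G),\;W\big),$$
*where $G$ is a standard Gumbel variable independent of $W$.*

We normalise $W$ by $\mathbb Ee^{-W}=1-\rho/2$. In the non-lattice case, $b_n$ can then be taken to be a median of $M_n$ given $S$. Theorems 1 and 2 give an exact criterion.

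**Corollary.** *For a non-lattice walk with $1<\mathbb EN<\infty$, outside the edge case, the following are equivalent: condition (E); tightness of the centred maximum given $S$; convergence in law of the centred maximum given $S$.*

**Theorem 3 (extremal process).** *In the non-lattice case of Theorem 2, the point processes $\mathcal E_n=\sum_{|v|=n}\delta_{\theta_*(V(v)-b_n)}$ are tight for the vague topology on $(-\infty,\infty]$. Every limit point is a decorated Poisson process of intensity $e^{-x}dx$, shifted by an independent copy of $\log W$. (A shift by $-\infty$ gives the empty process.)*

The method also works in higher dimension. A branching-stable point measure of exponent $-\alpha$ is built in [7] from a branching random walk $(\mathbf Z_n)$ of birth times and positions in $\mathbb R_+^2$. With the normalisation of [7], $\mathbf Z_1$ has intensity $\Gamma(\alpha)^{-1}x^{\alpha-1}dt\,dx$. Let $\mathfrak z_n$ be the smallest position of an individual of generation $n$ born by time $1$. Proposition 4.3 of [7] states that
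$$\mathfrak z_n/n^{1+1/\alpha}\to c_\alpha:=\alpha e^{-1-1/\alpha}\quad\text{in probability}.\tag{2}$$

**Theorem 4.** *Let $q_n$ be a median of $\mathfrak z_n$. For every branching-stable point measure of exponent $-\alpha$ there is a random variable $W\in(0,\infty)$ such that*
$$\mathbb P(\mathfrak z_n>q_n+n^{1/\alpha}y)\to\mathbb E\exp(-We^{\alpha y/c_\alpha}),\qquad y\in\mathbb R.$$

**Scope.** The centring is a quantile, and we do not expand it. Its second-order term is not universal, as [2, 6, 13] show. We do not prove that the decoration in Theorem 3 is the same along all subsequences. Condition (H) can fail when $\mathbb EN=\infty$, and it is not assumed in [2]. When it fails we prove only tightness.

**Method.** We follow the first line of descent that reaches a target at the front. Along this line, the truncated ratio of two solutions of the branching recursion is a supermartingale. By (1), the line has relative entropy $o(n)$ with respect to the tilted random walk. This determines the ratio at a typical time, and the supermartingale carries that information back to the root. It follows that all subsequential limits are travelling waves, and these were classified by Alsmeyer, Biggins and Meiners [4].

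The argument is a nonlinear relative of the Chung–Erdős and Stone ratio limit theorems, and of Avez's entropy argument. Following the first successful line is an idea from Geiger's construction of conditioned Galton–Watson trees.

## 2. A nonlinear ratio limit theorem

In Sections 2 and 3 the walk takes values in $\mathbb R^d$, ordered coordinatewise. Let $\ell$ be a nonzero linear form such that
$$\nu(dy):=e^{\ell(y)}\mu(dy)$$
is a probability measure. Fix a nondecreasing Borel function $f:\mathbb R^d\to[0,1]$ with $f\le e^\ell$. Define
$$Tu(x)=\mathbb E\Big[1-\prod_i\big(1-u(x+V_i)\big)\Big],$$
$$U_n(x)=T^nf(x)=\mathbb E\Big[1-\prod_{|v|=n}\big(1-f(x+V(v))\big)\Big],\qquad h_n=e^{-\ell}U_n .$$
Each $U_n$ is nondecreasing. Since $Tu(x)\le\int u(x+y)\mu(dy)$, we have $h_n\le1$.

Call $(k,s)\in\mathbb Z\times\mathbb R^d$ **admissible** if the following holds for every $\delta>0$. There are integers $p,q\ge1$ with $p-q=k$, and Borel sets $B,B'$ with $\nu^{*p}(B)>0$ and $\nu^{*q}(B')>0$, such that
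$$h_n(x+s)\ge e^{-\delta}h_n(x+y'-y)\qquad\text{for all }n,\ x,\ y\in B,\ y'\in B'.\tag{3}$$

**Lemma 5.** *Let $A=\operatorname{supp}\nu$, let $a\in A$, and let $\Delta$ be the group generated by $A-A$. In each of the following cases, all elements of the group $\Gamma$ are admissible.*

* *(a) $\Delta$ is dense, and $\Gamma=\mathbb Z\times\mathbb R^d$.*
* *(b) $d=1$, $\Delta=\sigma\mathbb Z$ with $\sigma>0$, and $\Gamma=\{(k,s):s\in-ka+\sigma\mathbb Z\}$.*
* *(c) $d=1$, $\Delta\ne\{0\}$, $\ell(x)=x$, $f(x)=1-\exp(-e^x)$, and $\Gamma=\mathbb Z\times\mathbb R$.*

*Proof.* Consider the pairs $(p-q,y'-y)$, where $y$ is a sum of $p\ge1$ points of $A$ and $y'$ is a sum of $q\ge1$ points of $A$. They form a group containing $(1,-a)$ and $\{0\}\times\Delta$. So for given $k=p-q$, the difference $y'-y$ can be any point of $-ka+\Delta$. Also $y\in\operatorname{supp}\nu^{*p}$ and $y'\in\operatorname{supp}\nu^{*q}$.

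In case (a), choose $y'-y$ close to $s$ and strictly below $s$ in every coordinate. Take small balls around $y$ and $y'$, and use that $U_n$ is nondecreasing.

In case (b), choose $y'-y=s$ and take singletons.

In case (c), $h_n(x)=e^{-x}\,\mathbb E[1-\exp(-e^x\sum_{|v|=n}e^{V(v)})]$ is nonincreasing. Choose $y'-y>s$ and take small balls. ∎

**Theorem 6 (ratio limit theorem).** *Let $(k,s)$ be admissible and $\varepsilon>0$. There is $\eta>0$ such that, for all large $n$ and all $x$ with $h_n(x)\ge e^{-\eta n}$,*
$$U_{n+k}(x+s)\ge(1-\varepsilon)\,(1\wedge e^{\ell(s)})\,U_n(x).$$

*Proof.* Let $n\to\infty$ along any sequence, and let $x=x_n$ satisfy $\log h_n(x)=o(n)$. It suffices to show that
$$\liminf\,U_{n+k}(x+s)/U_n(x)\ge1\wedge e^{\ell(s)}.$$

**Step 1: a Markov chain.** For $t\ge1$ and $U_t(z)>0$, define
$$P_{t,z}(dy)=\frac1{U_t(z)}\,\mathbb E\sum_i\delta_{V_i}(dy)\,U_{t-1}(z+V_i)\prod_{i'<i}\big(1-U_{t-1}(z+V_{i'})\big).$$
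The sum telescopes, so $P_{t,z}$ is a probability measure. Dropping the product gives
$$P_{t,z}(dy)\le\frac{h_{t-1}(z+y)}{h_t(z)}\,\nu(dy).\tag{4}$$
Let $X_0=x$. For $1\le j\le n$, let $X_j-X_{j-1}$ have conditional law $P_{n-j+1,X_{j-1}}$. Write $(\mathcal G_j)$ for the filtration of this chain, and put $H_j=h_{n-j}(X_j)\in(0,1]$.

Iterating (4) shows that, given $\mathcal G_t$, the law of the next $l$ increments is at most
$$\frac{h_{n-t-l}(X_t+y_1+\dots+y_l)}{H_t}\,\nu(dy_1)\cdots\nu(dy_l).\tag{5}$$

**Step 2: a supermartingale.** For sequences $u_i,w_i\in[0,1]$,
$$1-\prod_i(1-w_i)\ \ge\ 1-\prod_i(1-u_i\wedge w_i)\ \ge\ \sum_i(u_i\wedge w_i)\prod_{i'<i}(1-u_{i'}).$$
Take $u_i=U_{t-1}(z+V_i)$ and $w_i=U_{t-1+k}(z+s+V_i)$. Taking expectations and dividing by $U_t(z)$ gives
$$\frac{U_{t+k}(z+s)}{U_t(z)}\ge\int\Big(1\wedge\frac{U_{t-1+k}(z+y+s)}{U_{t-1}(z+y)}\Big)P_{t,z}(dy).$$
The right side is at most $1$. Hence
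$$R_j=1\wedge\frac{U_{n-j+k}(X_j+s)}{U_{n-j}(X_j)},\qquad0\le j\le n-|k|,$$
is a nonnegative supermartingale. In particular, for $u>0$,
$$R_0\ge u\,\mathbb P\big(\max_jR_j\ge u\big).\tag{6}$$

**Step 3: an entropy bound.** Put $Q_j=H_j/H_{j-1}$. By (4), $\mathbb E[1/Q_j]\le1$. Also
$$\sum_{j=1}^n\log Q_j=\log H_n-\log H_0\le-\log h_n(x).$$
The function $\chi(u)=\log u+1/u-1$ is nonnegative, and it is bounded away from $0$ outside any neighbourhood of $1$. The two bounds above give
$$\sum_{j=1}^n\mathbb E\chi(Q_j)\le-\log h_n(x)=o(n).$$
Fix $K$, and split $[1,n/2]$ into blocks of length $K$. Some block contributes $o(1)$ to this sum. So there are deterministic indices $j_n\le n/2$ such that
$$Q_{j_n+1},\dots,Q_{j_n+K}\to1\quad\text{in probability}.\tag{7}$$

**Step 4: a time at which $R$ is large.** Fix $\delta>0$ and take $p,q,B,B'$ as in (3). Put $\beta=\nu^{*p}(B)$ and $\beta'=\nu^{*q}(B')$. Fix an integer $J\ge1$ and apply (7) with $K=Jp+q$. For $t\in I_n:=\{j_n+ip:0\le i<J\}$, define the events
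$$D_t=\{X_{t+p}-X_t\in B\},$$
$$C_t=\Big\{\nu^{*q}\big(\{y'\in B':h_{n-t-q}(X_t+y')\ge e^{-\delta}H_t\}\big)>0\Big\}.$$

By (5) and (7),
$$\mathbb P(\text{no }D_t\text{ occurs})\le2(1-\beta)^J+\mathbb P(H_{j_n+Jp}>2H_{j_n})=2(1-\beta)^J+o(1).$$

Choose $\gamma>0$ with $e^\gamma(1-\beta')<1$. On the complement of $C_t$, which belongs to $\mathcal G_t$, (5) gives
$$\mathbb P\big(e^{-\delta}\le H_{t+q}/H_t\le e^\gamma\mid\mathcal G_t\big)\le e^\gamma(1-\beta')<1 .$$
By (7), the unconditional probability of this event tends to $1$. Therefore $\mathbb P(C_t)\to1$ for each of the $J$ times $t$.

Consequently, with probability at least $1-2(1-\beta)^J-o(1)$, there is $t\in I_n$ such that $D_t$ and $C_t$ occur and $H_t\ge e^{-\delta}H_{t+p}$. For this $t$, put $y=X_{t+p}-X_t\in B$ and choose $y'\in B'$ as in $C_t$. By (3),
$$h_{n-t-q}(X_{t+p}+s)\ge e^{-\delta}h_{n-t-q}(X_t+y')\ge e^{-3\delta}H_{t+p}.$$
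Since $n-t-q=n-(t+p)+k$, this says that $R_{t+p}\ge1\wedge e^{\ell(s)-3\delta}$. By (6),
$$\liminf R_0\ge(1\wedge e^{\ell(s)-3\delta})\big(1-2(1-\beta)^J\big).$$
Let $J\to\infty$ and then $\delta\to0$. ∎

## 3. Subsequential limits are travelling waves

Fix one of the cases of Lemma 5, with its group $\Gamma$. Let $T_\ell$ be the operator $T$ of the real-valued walk $\ell(V(v))$. A **front sequence** is a sequence $(x_n)$, indexed by an infinite set of positive integers, such that
$$\ell(x_n)=o(n),\qquad\liminf U_n(x_n)>0 .$$

**Lemma 7.** *Every front sequence has a subsequence along which*
$$U_{n+k}(x_n+s)\to\varphi(\ell(s))\qquad\text{for all }(k,s)\in\Gamma,\tag{8}$$
*where $\varphi:\mathbb R\to(0,1]$ is nondecreasing and $\varphi\ge T_\ell\varphi$. We have $\varphi=T_\ell\varphi$ if the following condition holds.*

**(D)** *For each $k\in\mathbb Z$ and $s\in\mathbb R^d$, the functions $y\mapsto U_{n+k}(x_n+s+y)$, for large $n$ in the subsequence, are dominated by one $\mu$-integrable function.*

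*Proof.* Let $(k,s),(k',s')\in\Gamma$. Theorem 6 gives $\liminf U_{n+k}(x_n+s)>0$. We can therefore apply it again at $(n+k,x_n+s)$, which gives
$$\liminf\frac{U_{n+k'}(x_n+s')}{U_{n+k}(x_n+s)}\ge1\wedge e^{\ell(s')-\ell(s)}.$$
Extract a subsequence converging on a countable dense subgroup of $\Gamma$. By the last inequality, the limit is a positive nondecreasing function $\varphi$ of $\ell(s)$ alone, and $\log\varphi$ is $1$-Lipschitz. Extend $\varphi$ continuously to the closure $\mathbb G$ of $\{\ell(s):(k,s)\in\Gamma\}$. Monotonicity of $U_n$ then gives (8) on all of $\Gamma$. If $\mathbb G$ is discrete, extend $\varphi$ to $\mathbb R$ by rounding its argument up to $\mathbb G$.

Now pass to the limit in
$$U_{n+k}(x_n+s)=\mathbb E\Big[1-\prod_i\big(1-U_{n+k-1}(x_n+s+V_i)\big)\Big],$$
noting that $(k-1,s+V_i)\in\Gamma$ a.s. The map $(u_i)\mapsto1-\prod(1-u_i)$ is lower semicontinuous under coordinatewise convergence. So Fatou's lemma gives $\varphi\ge T_\ell\varphi$ at $\ell(s)$. The same map is $1$-Lipschitz for the norm $\sum|u_i|$, so under (D) dominated convergence gives equality.

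These relations extend to $\mathbb R$. If $\mathbb G=\mathbb R$, use that $\varphi$ is continuous and $T_\ell\varphi$ is monotone. If $\mathbb G$ is discrete, use that rounding commutes with adding $\ell(V_i)\in\mathbb G$. ∎

**Lemma 8.** *Let $\varphi:\mathbb R\to[0,1]$ be nondecreasing, with $\varphi\ge T\varphi$ for a real-valued walk with $\mathbb EN>1$. Then each of $\varphi(-\infty)$ and $\varphi(+\infty)$ is either $0$ or at least $\rho$.*

*Proof.* Let $g(u)=\mathbb E[1-(1-u)^N]$ for $u\in(0,1]$. The function $g(u)/u$ is strictly decreasing, and $g(\rho)=\rho$. If $u>0$ is one of the two limits, letting $x\to\pm\infty$ in $\varphi(x)\ge T\varphi(x)$ gives $u\ge g(u)$. Hence $u\ge\rho$. ∎

The next lemma is used to verify (D).

**Lemma 9.** *In Lemma 7, suppose that $\varphi(-\infty)=0$. Let $j\ge1$, let $(-j,s_0)\in\Gamma$ with $\ell(s_0)\ge0$, and let $(0,w)\in\Gamma$. Suppose that*
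$$1<\Lambda\le e^{\ell(w)},\qquad\Lambda<\mu^{*j}\{y:y\ge s_0-w\}.$$
*Then for each $(k,s)\in\Gamma$ there is $C$ such that*
$$U_{n+k}(x_n+s-iw)\le C\Lambda^{-i}$$
*for all integers $i\ge0$ and all large $n$ in the subsequence.*

*Proof.* Replacing $(n,x_n)$ by $(n+k,x_n+s)$, we may assume $(k,s)=(0,0)$. Let $N'$ count the individuals of generation $j$ with $V(v)\ge s_0-w$. Put $\tilde g(u)=\mathbb E[1-(1-u)^{N'}]$, with $\tilde g(0)=0$. Since $\mathbb EN'>\Lambda$, there are $\varepsilon,\varepsilon_0>0$ such that
$$\tilde g((1-\varepsilon)u)\ge\min(\Lambda u,\varepsilon_0),\qquad u\in[0,1].$$

Take $\eta$ from Theorem 6 for $(-j,s_0)$ and $\varepsilon$. For large $n$ and any $x$, either $U_n(x-w)\le e^{\ell(x-w)-\eta n}$, or Theorem 6 applies at $x-w$ and gives
$$U_n(x)\ge\tilde g\big(U_{n-j}(x-w+s_0)\big)\ge\min\big(\Lambda U_n(x-w),\varepsilon_0\big).$$
Put $u_i=U_n(x_n-iw)$. For large $n$ we have $\ell(x_n)\le\eta n$, and so
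$$u_i<\varepsilon_0\quad\Longrightarrow\quad u_{i+1}\le\max(u_i/\Lambda,\ \Lambda^{-i-1}).$$
Choose $i_0$ with $\varphi(-i_0\ell(w))<\varepsilon_0$ and $\Lambda^{-i_0}<\varepsilon_0$. For large $n$, (8) gives $u_{i_0}<\varepsilon_0$. By induction, $u_i<\varepsilon_0\Lambda^{i_0-i}$ for all $i\ge i_0$. ∎

Return to a real-valued walk satisfying (E), outside the edge case. Replacing $V_i$ by $\theta_*(V_i-c)$, we may assume that it is **normalised**:
$$c=0,\qquad m(1)=1,\qquad m(\theta)>1\ \text{ for }\theta\in[0,\infty)\setminus\{1\}.\tag{9}$$
Then $\mu$ charges both $(0,\infty)$ and $(-\infty,0)$. We take $\ell(x)=x$. For non-lattice walks we set $\sigma=1$ as a notational convention.

**Proposition 10.** *Assume (9) and (H). Every limit $\varphi$ in Lemma 7 with $\varphi(-\infty)=0$ satisfies $\varphi=T\varphi$.*

*Proof.* Choose $\theta\in(0,1)$ with $m(\theta)<\infty$, and $\lambda\in(0,1)$ with $1-3\lambda>\theta(1+\lambda)$.

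The function $\kappa(\beta)=\log\int e^{-\beta y}\nu(dy)$ is convex. By (9) it is nonnegative, with $\kappa(0)=0$ and $\kappa(\lambda)>0$. Fix $0<v<\kappa(\lambda)/\lambda$. Then $\kappa(\beta)\ge\beta v$ for $\beta\ge\lambda$. So the Cramér rate function of $\nu$ satisfies
$$I(-v)=\sup_\beta\,(\beta v-\kappa(\beta))\le\lambda v .$$
Cramér's lower bound on $\mathbb R$, which needs no moment assumption, gives for large $j$
$$\nu^{*j}\big((-(1+\lambda)vj,\,-(1-\lambda)vj)\big)\ge e^{-2\lambda vj}.$$
Since $\mu^{*j}(dy)=e^{-y}\nu^{*j}(dy)$, it follows that
$$\mu^{*j}\big([-(1+\lambda)vj,\infty)\big)\ge e^{(1-3\lambda)vj}.$$

Choose $s_0\in[0,\sigma)$ with $(-j,s_0)\in\Gamma$, and $w\in\sigma\mathbb Z$ with $w-(1+\lambda)vj\in[\sigma,2\sigma)$. For large $j$, Lemma 9 applies with $\Lambda=e^{\theta w}$. By monotonicity, for each $k$ and $s$ we obtain $U_{n+k}(x_n+s+y)\le Ce^{\theta y}$ for all $y\in\mathbb R$. This proves (D). ∎

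## 4. Proof of Theorem 1

Take $f=\mathbf 1_{(0,\infty)}$, so that $U_n(x)=\mathbb P(M_n>-x)$.

**Outside the edge case.** Assume (9), and use case (a) or (b) of Lemma 5. Since $U_n(-\infty)=0$ and $U_n(+\infty)\ge\rho$, we can choose $x_n\in-L_n$ with
$$U_n(x_n-\sigma)<\rho/2\le U_n(x_n).\tag{10}$$
By (1), $x_n=o(n)$, so $(x_n)$ is a front sequence. Every limit $\varphi$ from Lemma 7 satisfies $\varphi(-\sigma)\le\rho/2\le\varphi(0)$. By Lemma 8,
$$\varphi(-\infty)=0,\qquad\varphi(+\infty)\ge\rho .$$
Also $U_n(x)-\mathbb P(M_n>-x,\,S)\to0$ uniformly in $x$. Thus every subsequence of $(M_n+x_n)$ has a further subsequence that is tight under $\mathbb P(\cdot\mid S)$. This proves tightness.

**The edge case.** Subtract $r$ from all steps. As in [14], we use that $M_{n+1}\le M_n$, which gives $U_n\ge TU_n$. Choose real $x_n$ satisfying (10) with $\sigma=1$. By Helly's theorem and Fatou's lemma, every subsequence of $U_n(x_n+\cdot)$ has a pointwise limit point $\varphi$ with $\varphi\ge T\varphi$. We conclude by Lemma 8 as before.

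**The converse.** Suppose that $\mathbb EN<\infty$ and that $M_n-b_n$ is tight given $S$. For large fixed $L$ and all large $n$,
$$\mathbb P(M_{n+1}>b_n+2L)\le\mu((L,\infty))+\mathbb EN\cdot\mathbb P(M_n>b_n+L)<\rho/2<\mathbb P(M_{n+1}>b_{n+1}-L).$$
Hence $b_{n+1}\le b_n+3L$, and $\mathbb P(M_n>Cn)\to0$ for some $C$.

If $\mu((C+1,\infty))=0$, then (E) is clear. Otherwise, for $K\ge C+2$, let
$$F_K=\Big\{\theta\ge0:\int e^{\theta(y\wedge K)}\mu(dy)\le e^{(C+1)\theta}\Big\}.$$
These sets are compact, do not contain $0$, and decrease with $K$. They are nonempty, by (1) applied to the walk with steps $V_i\wedge K$. At a common point $\theta$, monotone convergence gives $m(\theta)<\infty$. ∎

## 5. Proof of Theorem 2

Assume (9) and (H). We use the following results of Alsmeyer, Biggins and Meiners [4, Theorems 2.2, 3.1 and 6.2(a)], with weights $e^{V_i}$. Their hypotheses (A1)–(A3) follow from (9), and (A4b) is (H). Their hypothesis (A5) is the existence assumption below, which we will verify.

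**Theorem ABM.** *Suppose that the equation $W\overset d=\sum_ie^{V_i}W_i$ has a finite nonnegative solution that is not a.s. zero. Here the $W_i$ are i.i.d. copies of $W$, independent of $(V_i)$. Then:*

* *The law of $W$ is unique up to scale, and $(1-\mathbb Ee^{-tW})/t$ is slowly varying at $0$.*
* *$W$ can be realised as a function of the walk such that $W=\sum_{|v|=k}e^{V(v)}W_v$ a.s. for all $k$, where $W_v$ is the same function of the subtree of $v$.*
* *Put $\Psi(x)=1-\mathbb E\exp(-e^xW)$. Let $\varphi:\mathbb R\to[0,1]$ be nondecreasing and take some value in $(0,1)$, with $\varphi=T\varphi$ and $\varphi(-\infty)=0$. Then, for some $t\in\mathbb R$, we have $\varphi=\Psi(\cdot+t)$ on the closed group generated by $\operatorname{supp}\mu$.*

**Part 1.** Take $f(x)=1-\exp(-e^x)$ and case (c) of Lemma 5. Then $U_n(x)=1-\mathbb E\exp(-e^xW_n)$. Define $x_n$ by $U_n(x_n)=\rho/2$. The bounds $U_n(x)\le e^x$ and $W_n\ge e^{M_n}$, together with (1), give $x_n=o(n)$.

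By Lemmas 7 and 8 and Proposition 10, every subsequence has a further subsequence with a limit $\varphi$ such that
$$\varphi=T\varphi,\qquad\varphi(0)=\rho/2,\qquad\varphi(-\infty)=0.$$
By the continuity theorem, $t\mapsto1-\varphi(\log t)$ is the Laplace transform of a finite nonnegative variable that is not a.s. zero. The identity $\varphi=T\varphi$ says that this variable solves the equation of Theorem ABM. So that theorem applies.

The number $\mathbb P(W>0)$ is a positive fixed point of the function $g$ in Lemma 8, so it equals $\rho$. Hence $\{W>0\}=S$ a.s., and $\Psi$ is a continuous increasing bijection from $\mathbb R$ onto $(0,\rho)$. Scale $W$ so that $\Psi(0)=\rho/2$. By uniqueness in law, every limit $\varphi$ equals $\Psi$. Thus, along the full sequence,
$$U_{n+k}(x_n+s)\to\Psi(s)\qquad(k\in\mathbb Z,\ s\in\mathbb R).\tag{11}$$
The case $k=1$ gives $x_{n+1}-x_n\to0$.

We claim that (11), for any $f$, implies
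$$\mathbb E\Big[Y\prod_{|v|=n}\big(1-f(x_n+s+V(v))\big)\Big]\to\mathbb E\big[Y\exp(-e^sW)\big]\tag{12}$$
for every bounded measurable function $Y$ of the walk.

Let $\mathcal F_k$ be generated by the first $k$ generations. The conditional expectation of the product given $\mathcal F_k$ is
$$\xi_n=\prod_{|v|=k}\big(1-U_{n-k}(x_n+s+V(v))\big).$$
By (11),
$$\limsup_n\xi_n\le\xi:=\prod_{|v|=k}\big(1-\Psi(s+V(v))\big)=\mathbb E[\exp(-e^sW)\mid\mathcal F_k],$$
and $\mathbb E\xi_n\to\mathbb E\xi$. The variables are bounded, so $\xi_n\to\xi$ in $L^1$. This proves (12) for $\mathcal F_k$-measurable $Y$. The general case follows by approximation in $L^1$.

Put $a_n=e^{x_n}$. Apply (12) with $(s,Y)=(\log2,1)$ and with $(s,Y)=(0,e^{-W})$. This gives $\mathbb E(e^{-a_nW_n}-e^{-W})^2\to0$, which proves part 1.

**Part 2.** Take $f=\mathbf 1_{(0,\infty)}$ and $x_n$ as in (10). In cases (a) and (b) of Lemma 5 we have $\Gamma=\{(k,s):-s\in L_k\}$, and $\mathbb G$ is the closed group generated by $\operatorname{supp}\mu$. By Proposition 10 and Theorem ABM, every limit $\varphi$ equals $\Psi(\cdot+t)$ on $\mathbb G$ for some $t$.

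In particular, all limit points of $U_n(x_n)$ lie in $(0,\rho)$. So $t_n=\Psi^{-1}(U_n(x_n))$ is defined for large $n$ and is bounded. Put $b_n=t_n-x_n$.

Along a subsequence as in Lemma 7, we have $t_n\to t$ and $U_{n+k}(x_n+s)\to\Psi(s+t)$ for $s\in-L_k$. This convergence is uniform in $s\in-L_k$, because the functions are monotone, $\Psi$ is continuous, and the limits at $\pm\infty$ converge. Every subsequence has such a further subsequence. Therefore, for each fixed $k$,
$$\sup_{x\in L_{n+k}}\big|\mathbb P(M_{n+k}>x)-\Psi(b_n-x)\big|\to0.\tag{13}$$
The case $k=0$ is the asserted approximation. Taking $k=1$ and $x=-x_{n+1}$ gives
$$\Psi(t_{n+1})-\Psi(t_{n+1}+b_n-b_{n+1})\to0.$$
Since $(t_n)$ is bounded, $b_{n+1}-b_n\to0$.

**Part 3.** In the non-lattice case, (13) gives (11) with $-b_n$ in place of $x_n$. So (12) yields
$$\mathbb E[Y;\ M_n\le b_n+x]\to\mathbb E[Y\exp(-We^{-x})].$$
Take for $Y$ a bounded function of $W$ multiplied by $\mathbf 1_S$. Undoing the normalisation (9) completes the proof of all three parts. ∎

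## 6. Proof of Theorem 3

Assume (9). The idea of identifying the limit through its fixed-point equation follows Maillard and Mallein [17], who worked under stronger moment assumptions.

**Tightness.** Fix $x$ and $L$. Since $\mu$ charges $(0,\infty)$, there is $k$ with $p:=\mathbb P(M_k>L-x)>0$. By the branching property and (13),
$$\big(1-(1-p)^K\big)\,\mathbb P\big(\mathcal E_n([x,\infty))\ge K\big)\le\mathbb P(M_{n+k}>b_n+L)\to\Psi(-L).$$
Let $K\to\infty$ and then $L\to\infty$. This shows that $\mathcal E_n([x,\infty))$ is tight for each $x$, so $(\mathcal E_n)$ is tight.

**Laplace functionals.** Suppose that $\mathcal E_n\Rightarrow\mathcal E$ along a subsequence. Let $\mathcal T$ be the set of nonzero, bounded, continuous, nondecreasing functions $\psi\ge0$ that vanish near $-\infty$. It is closed under positive linear combinations and approximates indicators of half-lines. So Laplace functionals on $\mathcal T$ determine the law of a point process on $(-\infty,\infty]$.

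Let $\psi\in\mathcal T$ and $f=1-e^{-\psi}$. After a translation of $\psi$, we have
$$\varepsilon\mathbf 1_{(K,\infty)}\le f\le\mathbf 1_{(0,\infty)}$$
for some $\varepsilon,K>0$. By Theorem 2, $(-b_n)$ is then a front sequence for $f$, and its limit
$$\varphi(x)=1-\mathbb E\exp(-\langle\mathcal E,\psi(x+\cdot)\rangle)$$
satisfies $0<\varphi\le\Psi$. By Proposition 10 and Theorem ABM, there is $C(\psi)\in(0,\infty)$ such that
$$\mathbb E\exp(-\langle\mathcal E,\psi(x+\cdot)\rangle)=\mathbb E\exp(-C(\psi)e^xW),\qquad x\in\mathbb R.\tag{14}$$
It follows that $C(\psi(x+\cdot))=e^xC(\psi)$. Also $C(\varepsilon\psi)\to0$ as $\varepsilon\to0$, because $\langle\mathcal E,\psi\rangle<\infty$ a.s.

**Removing the shift.** Superpose $\lfloor1/\Psi(-y)\rfloor$ independent copies of $\mathcal E$, each translated by $-y$. By (14) and the slow variation in Theorem ABM, the Laplace functional of this superposition satisfies
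$$\big(1-\Psi(\log C(\psi)-y)\big)^{\lfloor1/\Psi(-y)\rfloor}\to e^{-C(\psi)}\qquad(y\to\infty).$$
Since $C(\varepsilon\psi)\to0$, the superpositions are tight. So there is a point process $\mathcal E^\circ$ with Laplace functional $e^{-C(\psi)}$ on $\mathcal T$.

The identity $C(\psi(x+\cdot))=e^xC(\psi)$ shows that $\mathcal E^\circ$ has no mass at $+\infty$. It also shows that $\mathcal E^\circ$ is exp-$1$-stable: if $e^u+e^v=1$, the superposition of two independent copies translated by $u$ and $v$ has the law of $\mathcal E^\circ$. By the representation theorem of Davydov, Molchanov and Zuyev [18], in the form proved by Maillard [16], every exp-$1$-stable point process is a decorated Poisson process of intensity $e^{-x}dx$. By (14), $\mathcal E$ has the law of $\mathcal E^\circ$ translated by an independent copy of $\log W$. ∎

## 7. Proof of Theorem 4

Map each atom $(t,x)$ of $\mathbf Z_1$ to the step $V=(1-t,\,c_\alpha-x)\in\mathbb R^2$. Put $\ell(y)=y_1+\alpha y_2/c_\alpha$. A direct integration gives
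$$\mathbb E\sum_ie^{\theta\ell(V_i)}=\big(e^{\theta-1}/\theta\big)^{1+\alpha},\qquad\theta>0.$$
So the projected walk $\ell(V(v))$ satisfies (9) and (H), and it is non-lattice. We have $\rho=1$ because $N=\infty$ a.s. Let $W$ and $\Psi$ be associated with the projected walk as in Section 5. The planar intensity $\mu$ has a density, so case (a) of Lemma 5 applies.

Take $f=\mathbf 1_{[0,\infty)^2}$. The law of $\mathbf Z_n$ is invariant under $(t,x)\mapsto(u^{-\alpha}t,ux)$ for all $u>0$ [7, Section 2]. Therefore
$$U_n(0,y)=\mathbb P\big(\mathbf Z_n([0,n]\times[0,nc_\alpha+y])\ge1\big)=\mathbb P\big(\mathfrak z_n\le n^{1/\alpha}(nc_\alpha+y)\big).$$
Put $x_n=(0,\,n^{-1/\alpha}q_n-nc_\alpha)$. The law of $\mathfrak z_n$ has no atoms, because the intensity of $\mathbf Z_n$ has a density. So $U_n(x_n)=1/2$. By (2), $x_n=o(n)$. Thus $(x_n)$ is a front sequence. Every limit $\varphi$ has $\varphi(0)=1/2$, and hence $\varphi(-\infty)=0$ by Lemma 8.

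For large $K$, both $\mu\{y\ge(-K,0)\}$ and $\mu\{y\ge(0,-K)\}$ exceed $1$. Apply Lemma 9 with $j=1$, $s_0=0$, $\Lambda$ close to $1$, and $w=(K,0)$ or $w=(0,K)$. By monotonicity there is $\gamma>0$ such that, for each $k$ and $s$,
$$U_{n+k}\big(x_n+s+(1-t,c_\alpha-x)\big)\le C\min(e^{-\gamma t},e^{-\gamma x})\le Ce^{-\gamma(t+x)/2},\qquad t,x\ge0.$$
This bound is integrable against $x^{\alpha-1}dt\,dx$, so (D) holds and $\varphi=T_\ell\varphi$.

By Theorem ABM and $\varphi(0)=1/2=\Psi(0)$, we get $\varphi=\Psi$. The limit does not depend on the subsequence, so
$$\mathbb P(\mathfrak z_n\le q_n+n^{1/\alpha}y)=U_n\big(x_n+(0,y)\big)\to\Psi(\alpha y/c_\alpha).\qquad∎$$

## References

1. L. Addario-Berry, B. Reed. Minima in branching random walks. *Ann. Probab.* 37 (2009).
2. E. Aïdékon. Convergence in law of the minimum of a branching random walk. *Ann. Probab.* 41 (2013).
3. E. Aïdékon, Z. Shi. The Seneta–Heyde scaling for the branching random walk. *Ann. Probab.* 42 (2014).
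4. G. Alsmeyer, J. D. Biggins, M. Meiners. The functional equation of the smoothing transform. *Ann. Probab.* 40 (2012), 2069–2105.
5. M. Bachmann. Limit theorems for the minimal position in a branching random walk with independent logconcave displacements. *Adv. Appl. Probab.* 32 (2000).
6. J. Barral, Y. Hu, T. Madaule. The minimum of a branching random walk outside the boundary case. *Bernoulli* 24 (2018), 801–841.
7. J. Bertoin, A. Cortines, B. Mallein. Branching-stable point measures and processes. arXiv:1805.04316.
8. J. Bertoin, H. Yang. Scaling limits of branching random walks and branching stable processes. arXiv:2103.07404.
9. J. D. Biggins, A. E. Kyprianou. Seneta–Heyde norming in the branching random walk. *Ann. Probab.* 25 (1997).
10. P. Boutaud, P. Maillard. Seneta–Heyde norming for branching random walks with α-stable spine. arXiv:2004.03393.
11. M. Bramson, J. Ding, O. Zeitouni. Convergence in law of the maximum of nonlattice branching random walk. arXiv:1404.3423.
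12. M. Bramson, O. Zeitouni. Tightness for a family of recursion equations. *Ann. Probab.* 37 (2009), 615–653.
13. X. Chen, H. Hou. Minimum and extremal process for a branching random walk outside the boundary case. arXiv:2601.07129.
14. F. M. Dekking, B. Host. Limit distributions for minimal displacement of branching random walks. *Probab. Theory Related Fields* 90 (1991).
15. T. Madaule. Convergence in law for the branching random walk seen from its tip. *J. Theoret. Probab.* 30 (2017).
16. P. Maillard. A note on stable point processes occurring in branching Brownian motion. *Electron. Commun. Probab.* 18 (2013).
17. P. Maillard, B. Mallein. On the branching convolution equation $\mathcal E=\mathcal Z\circledast\mathcal E$. arXiv:2106.02544.
18. Y. Davydov, I. Molchanov, S. Zuyev. Strictly stable distributions on convex cones. *Electron. J. Probab.* 13 (2008).
19. Z. Shi. *Branching Random Walks.* Lecture Notes in Mathematics 2151, Springer, 2015.
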